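\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fisher--Hartwig asymptotics for products of random matrices\\
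and other polynomial ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fisher--Hartwig asymptotics describe the joint moments of the characteristic polynomial
and the eigenvalue counting function of a random matrix. For unitary invariant ensembles
they follow from the theory of orthogonal polynomials. We obtain them, including the
multiplicative constant, for three families that lack this structure: products of Ginibre
matrices, Laguerre Muttalib--Borodin ensembles with any $\theta>0$, and the GUE with a
general bounded external source. Any finite number of root and jump singularities in the
bulk is allowed. The three results follow from one theorem on polynomial ensembles, in
which the constant is produced by a differential identity for a Hamiltonian. We deduce
thinned gap probabilities, a central limit theorem and a rigidity bound.
\end{abstract}

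\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

The characteristic polynomial and the counting function of a large random Hermitian matrix
fluctuate on every scale between the eigenvalue spacing and the width of the spectrum.
If $\lambda_1,\dots,\lambda_n$ are the eigenvalues, their joint moments are the averages
$\E\prod_i g(\lambda_i)$ with
\begin{equation}\label{eq:g}
g(y)=e^{h(y)}\prod_{j=1}^m|y-x_j|^{2\alpha_j}e^{-2\pi\nu_j\mathbf 1_{y<x_j}},
\qquad \alpha_j>-\tfrac12,\quad \nu_j\in\R,
\end{equation}
where $h$ is smooth. The points $x_j$ are called Fisher--Hartwig singularities. The jumps
also describe thinning. If each eigenvalue is kept independently with probability
$1-e^{-2\pi\nu}$, a single jump at $x$ gives the probability that none is left below $x$.

Many matrix models lead to a \emph{polynomial ensemble} \cite{KS}, that is, a probability
density on $\R^n$ proportional to
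\begin{equation}\label{eq:PE}
\prod_{i<j}(\lambda_j-\lambda_i)\,\det\big(w_k(\lambda_i)\big)_{i,k=1}^n .
\end{equation}
Unitary invariant ensembles correspond to $w_k(y)=y^{k-1}w(y)$. The GUE with an external
source \cite{BH,Joh} corresponds to $w_k(y)=e^{-n(y-a_k)^2/2}$. For the squared singular
values of a product of Ginibre matrices the $w_k$ are Meijer $G$-functions \cite{AIK,KZ},
and the Muttalib--Borodin ensembles \cite{Bor,Mut} are a further example.

In the unitary invariant case $\E\prod_i g(\lambda_i)$ is a ratio of Hankel determinants,
and a $2\times2$ Riemann--Hilbert (RH) problem is available. The asymptotics were found
for the GUE in \cite{Kra,IK}, for one-cut potentials in \cite{BWW,Ch19}, for hard edges in
\cite{CG} and for several cuts in \cite{CFWW}; the Toeplitz analogue is \cite{DIK}.
They underlie the optimal rigidity estimates of \cite{CFLW}.

Much less is known for other polynomial ensembles. Smooth statistics obey central limit
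theorems \cite{BD,Lam}, and integer moments have exact determinantal expressions
\cite{ASW,FGS}. The two results closest to ours are the following. Charlier \cite{Ch22}
treated Muttalib--Borodin determinants on a compact interval away from the origin, up to
an undetermined bounded factor. Charlier and Claeys \cite{CC} treated one jump, with the
constant, for the limiting hard edge processes of the product and Muttalib--Borodin models.
Thinned gap asymptotics have also been derived for the Pearcey, hard edge Pearcey and
tacnode processes \cite{DXZ0,DXZ,Xu}. To our knowledge, the problem with general root and
jump singularities has remained open for the product, Laguerre Muttalib--Borodin and
external source ensembles themselves. One obstacle is that their RH problems are large
and, for a general source or irrational $\theta$, have no fixed finite size.

We solve this problem by adapting the strategy of Dai, Xu and Zhang for the hard edge
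Pearcey determinant \cite{DXZ}. Three features of their work are used here. The undeformed
problem serves as its own parametrix at the edge. The global effect of a singularity is a
product of powers on the uniformizing plane of the spectral curve. The constant comes from
integrating in the deformation parameter, by means of an identity that turns a Hamiltonian
into a total derivative; such identities go back to \cite{IP,BIP}. What we add is a scalar
integral equation that replaces the matrix RH problem, together with a compactness argument
that solves it asymptotically without any analysis at the edges.

\section{Main results}

We consider a sequence of ensembles \eqref{eq:PE} whose weights may depend on $n$ and have
finite moments of all orders. The correlation kernel is $K_n(x,y)=\sum_{k<n}x^kq_k(y)$,
where the $q_k$ lie in the span of the weights and $\int y^lq_k(y)\ud y=\delta_{kl}$ for
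$0\le l<n$. Our hypotheses concern the averaged ratio
\[
\cR_n(x,z)=\E\prod_{i=1}^n\frac{x-\lambda_i}{z-\lambda_i},\qquad x\in\C,\quad z\in\C\setminus\R .
\]
Let $R_0>0$ and $\D=\C\setminus[-R_0,R_0]$. Let $\omega$ be analytic and injective on $\D$
with $\omega(z)=z+O(1)$ at infinity. Let $E_n$ be analytic and zero-free on $\D$ with
$E_n(z)=z^n(1+O(1/z))$. Both are assumed real on $\D\cap\R$. In the half-planes $\C_\pm$
we write $\ell_n=\log E_n=n\log z+O(1/z)$. Put
\[
C(x,z)=\log\frac{\omega(x)-\omega(z)}{x-z},\qquad
r(x,z)=\frac{(x-z)\sqrt{\omega'(x)}\sqrt{\omega'(z)}}{\omega(x)-\omega(z)},
\]
with branches such that $C=0$ and $\sqrt{\omega'}=1$ at infinity.

Given disjoint discs $\cU_j$ centred in $(-R_0,R_0)$, we glue two copies $\cU_j^\pm$ of
$\cU_j$ to $\D$ along $\cU_j\cap\C_\pm$ and call the resulting surface $\widehat\D$. The
two points above $x\in\cU_j$ are denoted by $x^\pm$. For real $x$ they represent $x\pm i0$.

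\begin{definition}\label{def:reg}
The sequence is \emph{regular with bulk $J$}, an open subset of $(-R_0,R_0)$, if any
finitely many points of $J$ are the centres of discs $\cU_j$ for which the following hold
when $n$ is large.
\begin{enumerate}
\item[(R1)] $\omega$ and $E_n$ continue analytically to $\widehat\D$, where $\omega$ is
injective, $E_n$ is zero-free and $\ell_n'/n$ converges locally uniformly. For real
$x\in\cU_j$,
\[
\Im\omega(x^+)>0,\qquad \rho(x):=-\lim_{n\to\infty}\frac{\Im\ell_n'(x^+)}{\pi n}>0 .
\]
\item[(R2)] $\cR_n(x,\cdot)$ continues analytically to each $\cU_j^\pm$, and
\begin{align*}
\cR_n(x,z)&=\frac{E_n(x)}{E_n(z)}\big(r(x,z)+o(1)\big),&&x\in\D,\\
\cR_n(x,z)&=\sum_\pm\frac{E_n(x^\pm)}{E_n(z)}\,r_n^\pm(x,z),
\quad r_n^\pm(x,z)\to r(x^\pm,z),&&x\in\cU_j,
\end{align*}
with $r_n^\pm$ analytic. The convergence is uniform for $x$ in compact sets and $z$ in
compact subsets of $\widehat\D$, real points of $\D$ being omitted for $z$.
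\item[(R3)] There is a constant $C_0$ such that
$|K_n(x,y)|\le e^{C_0n}(1+|x|)^n|y|^{-2n}$ for $x\in\C$ and real $|y|\ge R_0$, and such
that on each closed subset of $\C$ contained in $\D$, for large $n$,
\[
e^{-C_0n}\le|E_n(z)|(1+|z|)^{-n}\le e^{C_0n}.
\]
\end{enumerate}
\end{definition}

Nothing is assumed about the edges, or about the number of intervals in the spectrum.
For $x\in J$ define the centred field
\[
Z_n(x)=\sum_{i=1}^n\log(x+i0-\lambda_i)-\ell_n(x^+).
\]
Its real part is the centred logarithm of the modulus of the characteristic polynomial.
Its imaginary part is $-\pi(N_n(x)-\overline N_n(x))$, where $N_n(x)$ is the number of
points below $x$ and $\overline N_n(x)=n-\Im\ell_n(x^+)/\pi$. Let $h$ be real on $\R$, and
bounded and analytic in a strip around $\R$. With $\mathcal C$ a positively oriented loop
around $[-R_0,R_0]$ in that strip, set
\begin{gather*}
Z_n[h]=\sum_{i=1}^nh(\lambda_i)-\frac1{2\pi i}\oint_{\mathcal C}h\,\ell_n'\ud z,\\
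m_h(x)=\frac1{2\pi i}\oint_{\mathcal C}h(z)\,\partial_zC(x,z)\ud z,\qquad
\sigma^2(h)=\frac1{2\pi i}\oint_{\mathcal C}h\,m_h'\ud z .
\end{gather*}
With $b_j=\alpha_j-i\nu_j$, the statistic $\sum_i\log g(\lambda_i)$ differs by an explicit
constant from
\begin{equation}\label{eq:X}
X_n=Z_n[h]+2\Re\sum_{j=1}^mb_jZ_n(x_j).
\end{equation}

\begin{theorem}\label{thm:main}
Let the sequence be regular, let $x_1<\dots<x_m$ lie in $J$, and let $\Re b_j>-\frac12$.
As $n\to\infty$,
\begin{align}
\log\E e^{X_n}={}&\sum_{j=1}^m\bigg[|b_j|^2\log\big(4\pi n\rho(x_j)\Im\omega(x_j^+)\big)
+\log\frac{G(1+b_j)G(1+\bar b_j)}{G(1+b_j+\bar b_j)}\bigg]\notag\\
&+\sum_{j=1}^m\Re\big(b_j^2\,C(x_j^+,x_j^+)+2b_jm_h(x_j^+)\big)+\tfrac12\sigma^2(h)\notag\\
&+2\sum_{j<k}\Re\big(b_jb_k\,C(x_j^+,x_k^+)+b_j\bar b_k\,C(x_j^+,x_k^-)\big)+o(1),
\label{eq:main}
\end{align}
where $G$ is the Barnes function. The error is uniform for $(x_j,b_j)_{j=1}^m$ in compact
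subsets of the stated range.
\end{theorem}

We apply this to two families. For the first, fix $\theta_k,\beta_k>0$, $1\le k\le L$, and
put $\Theta=\sum_k\theta_k$. Let the weights be $(y\partial_y)^{l}w$, $0\le l<n$, on
$(0,\infty)$, where
\begin{equation}\label{eq:M}
\int_0^\infty y^sw(y)\ud y=\mathsf M(s):=\prod_{k=1}^L\Gamma(\theta_ks+\beta_k)(\theta_kn)^{-\theta_ks}.
\end{equation}
If all $\theta_k=1$ and the $\beta_k$ are integers, this describes the squared singular
values of a product of $L$ complex Ginibre matrices with entries of variance $1/n$ and
dimensions $n$ and $n+\beta_k-1$ \cite{AIK}. If $L=1$, then $\lambda_i=\mu_i^\theta$, where
the $\mu_i$ have the Muttalib--Borodin density proportional to
$\prod_{i<j}(\mu_j-\mu_i)(\mu_j^\theta-\mu_i^\theta)\prod_i\mu_i^{\beta_1-1}e^{-\theta n\mu_i}$.
The general case is a product of such models \cite{KK}.

The second family consists of the eigenvalues of $A_n+W_n$, where $W_n$ has density
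proportional to $e^{-n\operatorname{Tr}W^2/2}$ on Hermitian matrices. We assume that $A_n$
is deterministic and Hermitian, that $\sup_n\|A_n\|<\infty$, and that its empirical
spectral measure $\fa_n$ converges weakly to some $\fa$.

\begin{theorem}\label{thm:models}
Both families are regular, so \eqref{eq:main} holds for them with the following data.
\begin{enumerate}
\item[\rm(a)] For \eqref{eq:M}, $J=(0,x_*)$ with $x_*=(\Theta+1)^{\Theta+1}/\Theta^\Theta$, and
\[
z=\omega\Big(1+\frac1\omega\Big)^{\Theta+1},\qquad
E_n(z)=\omega^ne^{n\Theta/\omega}\Big(1+\frac1\omega\Big)^{\varkappa},\qquad
\varkappa=\sum_{k=1}^L\Big(\frac{\theta_k+1}2-\beta_k\Big).
\]
The function $\rho$ is the Fuss--Catalan density with parameter $\Theta$.
\item[\rm(b)] For $A_n+W_n$, let $\mu_n$ and $\mu$ be the free convolutions of $\fa_n$ and
$\fa$ with the semicircle law. Then $\rho$ is the density of $\mu$, $J=\{\rho>0\}$, and
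\[
z=\omega+\int\frac{\ud\fa(a)}{\omega-a},\qquad \ell_n(z)=n\int\log(z-y)\ud\mu_n(y).
\]
\end{enumerate}
\end{theorem}

For $A_n=0$ and one singularity at the origin, \eqref{eq:main} gives the factor
$(2n)^{\alpha^2}(8n)^{\nu^2}$ times the Barnes quotient, as in \cite{Ch19}. Part (b) allows
several cuts, cusps and outliers, and no theta functions appear, in contrast with
\cite{CFWW}. We do not obtain a rate of convergence, and we do not treat singularities
that merge or approach an edge.

\begin{corollary}\label{cor}
For a regular sequence and $x\in J$, $\nu\in\R$,
\begin{equation}\label{eq:thin}
\E e^{-2\pi\nu N_n(x)}\sim G(1+i\nu)G(1-i\nu)
\bigg(\frac{4\pi n\rho(x)\Im\omega(x^+)}{|\omega'(x^+)|}\bigg)^{\nu^2}e^{-2\pi\nu\overline N_n(x)} .
\end{equation}
For distinct $x_j\in J$, the variables $Z_n(x_j)/\sqrt{\log n}$ converge jointly to
independent standard complex Gaussians. For every compact interval $I\subset J$ and
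$\epsilon>0$,
\[
\mathbb P\Big(\sup_{x\in I}|N_n(x)-\overline N_n(x)|\le\big(\tfrac1\pi+\epsilon\big)\log n\Big)\to1 .
\]
\end{corollary}

\begin{proof}
Take $m=1$, $h=0$, $b_1=-i\nu$ to get \eqref{eq:thin}. With $b_j=c_j/\sqrt{\log n}$, the
right side of \eqref{eq:main} tends to $\sum_j|c_j|^2$, which gives the central limit
theorem. By \eqref{eq:thin} with $\nu=\pm1$ and Markov's inequality, a deviation larger
than $(1/\pi+\epsilon/2)\log n$ at a given point of $I$ has probability
$O(n^{-1-\pi\epsilon})$. Sum this over a grid of mesh $1/n$. Between grid points $N_n$ is
monotone and $\overline N_n$ changes by $O(1)$.
\end{proof}

For the GUE the constant $1/\pi$ is optimal \cite{CFLW}.

Section \ref{sec:eq} derives an integral equation for the averaged ratio in the ensemble
tilted by $g$. Section \ref{sec:ham} introduces the local model and its Hamiltonian.
The equation is analysed for large $n$ in Section \ref{sec:asy}, and the two theorems are
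proved in Section \ref{sec:proofs}. The appendices contain the confluent hypergeometric
parametrix and the construction of some contours.

\section{An integral equation formulation}\label{sec:eq}

\subsection{Characterization of the averaged ratio}

Let $\E_g$ denote expectation for the polynomial ensemble with weights $gw_k$, and put
\[
\cK^g(x,z)=\frac1{x-z}\,\E_g\prod_{i=1}^n\frac{x-\lambda_i}{z-\lambda_i},\qquad
\cS^g(z)=\E_g\sum_{i=1}^n\frac1{z-\lambda_i}.
\]
We write $\cK$ when $g=1$. The next lemma is known in closely related forms \cite{DF,ASW}.

\begin{lemma}\label{lem:char}
For $z\notin\R$, the function $\cK^g(x,z)-(x-z)^{-1}$ is a polynomial in $x$ of degree less
than $n$, with value $\cS^g(z)$ at $x=z$. Moreover,
\begin{equation}\label{eq:orth}
\int_\R K_n(x,y)g(y)\cK^g(y,z)\ud y=0,\qquad
\cK(x,z)=\frac1{x-z}+\int_\R\frac{K_n(x,y)}{z-y}\ud y .
\end{equation}
\end{lemma}

\begin{proof}
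The first statement is immediate. With $\lambda_{n+1}=y$, the integral
$\int w_k(y)g(y)\cK^g(y,z)\ud y$ is a multiple of
\[
\int_{\R^{n+1}}\prod_{i<j\le n+1}(\lambda_j-\lambda_i)\prod_{i=1}^{n+1}\frac{g(\lambda_i)}{z-\lambda_i}\;
w_k(\lambda_{n+1})\det\big(w_l(\lambda_i)\big)_{i,l=1}^n\ud\lambda .
\]
Antisymmetrizing the last two factors produces a determinant in which $w_k$ occurs twice.
This proves the first identity. The second follows from the first with $g=1$, because $K_n$
reproduces polynomials of degree less than $n$.
\end{proof}

\subsection{An equation on a fixed contour}

Fix $\kappa\in(0,1)$ with $\kappa>-2\alpha_j$ for all $j$. Take $R>R_0$ large and $\eta>0$
small, so that $h$ is analytic for $|\Im x|\le2\eta$ and the disc $|x-x_j|\le3\eta$ lies in
$\cU_j$. The segments $\Sigma_j=x_j+i[-\eta,\eta]$ cut the rectangle
$Q=\{|\Re x|<R,\ |\Im x|<\eta\}$ into $m+1$ rectangles. In each of them $g$ continues
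analytically from the real axis, without zeros. Let
$\Sigma=\partial Q\cup\bigcup_j\Sigma_j$. The symbol $\oint_\Sigma$ denotes the sum of the
integrals over the positively oriented boundaries of these rectangles, with $g$ evaluated
from inside. Fix $z\notin\R\cup\Sigma$ and set
\[
P(x)=E_n(z)\,\cK^g(x,z).
\]

\begin{proposition}\label{prop:eq}
For $x\in Q\setminus\Sigma$, $x\ne z$,
\begin{equation}\label{eq:E}
g(x)P(x)=-\frac1{2\pi i}\oint_\Sigma\cK(x,s)g(s)P(s)\ud s
+\mathbf 1_Q(z)\,g(z)E_n(z)\cK(x,z)-T(x),
\end{equation}
where $T(x)=\int_{|y|>R}K_n(x,y)g(y)P(y)\ud y$.
\end{proposition}

\begin{proof}
For $y\notin\Sigma$, the residue theorem gives
\begin{equation}\label{eq:res}
\frac1{2\pi i}\oint_\Sigma\frac{g(s)P(s)}{s-y}\ud s
=\mathbf 1_Q(y)g(y)P(y)+\mathbf 1_Q(z)\frac{g(z)E_n(z)}{z-y}.
\end{equation}
Multiply by $K_n(x,y)$ and integrate over real $y$. Fubini's theorem applies, since the
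absolute integral over $\Sigma$ is $O(|y-x_j|^{-\kappa})$ near $x_j$ and logarithmic near
$\pm R$, while $K_n(x,\cdot)$ is bounded near these points by (R2) and (R3). By
\eqref{eq:orth},
\[
\frac1{2\pi i}\oint_\Sigma\Big(\cK(x,s)-\frac1{x-s}\Big)g(s)P(s)\ud s
=-T(x)+\mathbf 1_Q(z)g(z)E_n(z)\Big(\cK(x,z)-\frac1{x-z}\Big).
\]
Now use \eqref{eq:res} once more, with $y=x$.
\end{proof}

Near $x_j$ the kernel splits into two parts, and the pole can be placed in just one of them.

\begin{lemma}\label{lem:split}
Let $\eta$ be small and $|x-x_j|\le\eta$. Let $s\notin\R$ lie on $\Sigma$ or within distance
$2\eta$ of some $x_k$. Then
\[
\cK(x,s)=\sum_\pm\frac{E_n(x^\pm)}{E_n(s)}\,k^\pm(x,s),\qquad |k^\pm(x,s)|\le\frac C{|x-s|},
\]
with $k^\pm$ meromorphic in $x$. If $s\in\C_\mp$ and $|s-x_j|\le2\eta$, then $k^\pm(x,s)$ is
analytic in $x$ and bounded by $C$. The constant does not depend on $n$.
\end{lemma}

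\begin{proof}
For $|s-x_j|>2\eta$ take $k^\pm=r_n^\pm/(x-s)$. Otherwise suppose $s\in\C_+$; the other case
is symmetric. Put $e_n(x)=r_n^-(x,x^+)$. Since $\cR_n(x,x)=1$, analytic continuation gives
\[
e_n(x)=\frac{E_n(x^+)}{E_n(x^-)}\big(1-r_n^+(x,x^+)\big).
\]
The functions $e_n$ are uniformly bounded near $x_j$. By (R1) they are
$O(e^{-cn|\Im x|})$ in a lower half-disc. The two-constants theorem yields
$|e_n|\le Ce^{-c'n}$ in a fixed disc around $x_j$. Choose $\eta$ so small that
$|E_n(x^-)/E_n(x^+)|\le e^{c'n/2}$ for $|x-x_j|\le\eta$, and take
\[
k^-=\frac{r_n^-(x,s)-e_n(x)}{x-s},\qquad
k^+=\frac{r_n^+(x,s)+e_n(x)E_n(x^-)/E_n(x^+)}{x-s}.
\]
Cauchy's estimate in the second variable of $r_n^-$ bounds $k^-$.
\end{proof}

\section{The local model and differential identities}\label{sec:ham}

Let $b=\alpha-i\nu$ with $\alpha>-\frac12$. Appendix \ref{app:chf} gives a $2\times2$ matrix
$\Psi(\zeta)$ with columns $\bm$ and $\mathbf A$ and the following properties. The column
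$\bm$ is entire, and $\bm(0)=(1,1)^t$. The column $\mathbf A$ is analytic off $i\R$, and its
boundary values from the right and from the left satisfy
\begin{equation}\label{eq:jump}
\mathbf A_+-\mathbf A_-=\mathsf w\,\bm,\qquad
\mathsf w(\zeta)=|\zeta|^{2\alpha}e^{\pm\pi\nu}\quad\text{for }\arg\zeta=\mp\tfrac\pi2 .
\end{equation}
The determinant of $\Psi$ is a nonzero constant, and
\begin{equation}\label{eq:bounds}
|\bm(\zeta)|\le Ce^{|\Re\zeta|/2}(1+|\zeta|)^{-\alpha},\qquad
|\mathbf A(\zeta)|\le Ce^{-|\Re\zeta|/2}(1+|\zeta|)^{\alpha}(1+|\zeta|^{-\kappa}).
\end{equation}
Let $\bu$ be the first row of $\Psi^{-1}$. Then $\bu\bm=1$, and $\bu$ obeys the same bound
as $\mathbf A$. With $\sigma_3=\operatorname{diag}(1,-1)$,
\begin{equation}\label{eq:ode}
\bm'=\Big(\frac{\sigma_3}2+\frac B\zeta\Big)\bm,\qquad
\bu'=-\bu\Big(\frac{\sigma_3}2+\frac B\zeta\Big),\qquad
B=\begin{pmatrix}-\bar b&\bar b\\ b&-b\end{pmatrix}.
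\end{equation}
This is a Hamiltonian system with Hamiltonian
\[
H(\zeta)=\bu\Big(\frac{\sigma_3}2+\frac B\zeta\Big)\bm=\bu\bm' .
\]
The following proposition plays the part of the differential identities in
\cite[Section 4.2]{DXZ}. A dot denotes the derivative at $\gamma=1$ after $b$ is replaced
by $\gamma b$, with $\gamma$ real.

\begin{proposition}\label{prop:H}
We have $H=(\zeta H+\bu\dot\bm)'$. As $\zeta\to\infty$ with $|\arg\zeta|\le\pi/3$,
\begin{equation}\label{eq:intH}
\int_0^\zeta\big(H(\xi)-\tfrac12\big)\ud\xi=-\bar b\log\zeta-\Lambda(b)+o(1),
\end{equation}
uniformly for $b$ in compact sets, where $\psi=\Gamma'/\Gamma$ and
\[
\Lambda(b)=\bar b+b\,\psi(1+b)-(b+\bar b)\,\psi(1+b+\bar b).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:ode}, $(\zeta H)'=\frac12\bu\sigma_3\bm$. Since $\dot B=B$, we also have
$(\bu\dot\bm)'=\bu B\bm/\zeta$. Adding these gives the identity. As $\zeta\to0$, we have
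$\bu=O(|\zeta|^{-\kappa})$ and $\dot\bm=O(\zeta)$, so $\zeta H+\bu\dot\bm\to0$. At infinity,
\eqref{eq:asym} gives $u_1m_1=1+O(\zeta^{-2})$ and
\[
\zeta H=\frac\zeta2-\bar b+O(\zeta^{-1}),\qquad
\bu\dot\bm=(b+\bar b)\psi(1+b+\bar b)-b\,\psi(1+b)-\bar b\log\zeta+o(1).
\]
Their sum is $\int_0^\zeta H$, which proves \eqref{eq:intH}.
\end{proof}

\section{Asymptotic analysis of the integral equation as $n\to\infty$}\label{sec:asy}

To obtain uniform statements, we let $x_j$, $b_j$ and a scalar multiple of $h$ depend on
$n$. After passing to a subsequence they converge to admissible values, to which all
limiting objects refer. The segments $\Sigma_j$ then move by translations that tend to
zero, and we suppress this in the notation. Constants $C$ do not depend on $n$ or $z$.

Define the function $d$ on $\D$ by
\begin{equation}\label{eq:d}
\log d(x)=m_h(x)+\sum_{j=1}^m\big(b_jC(x,x_j^+)+\bar b_jC(x,x_j^-)\big).
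\end{equation}
Near $x_j$ we use
\[
V(x)=\tfrac12\big(\ell_n(x^+)+\ell_n(x^-)\big),\qquad
\zeta(x)=\int_{x_j}^x\big(\ell_n'(s^+)-\ell_n'(s^-)\big)\ud s .
\]
By (R1), $\zeta/n$ converges to a conformal map with derivative $-2\pi i\rho(x_j)$ at $x_j$.
It sends real points to $i\R$ and the upper half-disc into $\Re\zeta>0$. Also
$|E_n(x^\pm)|=|e^{V\pm\zeta/2}|$, so that $|E_n(x)|=|e^V|e^{|\Re\zeta|/2}$ on $\D$.
Near $x_j$, the functions $\Psi$ and $H$ are taken with $b=b_j$.

\begin{proposition}\label{prop:S}
\begin{enumerate}
\item[\rm(i)] For each $\epsilon>0$ we have $|\cS^g(z)-\ell_n'(z)|\le C|z|^{-2}$ on
$|\Im z|\ge\epsilon$, and $\cS^g(z)-\ell_n'(z)\to d'(z)/d(z)$ locally uniformly off $\R$.
\item[\rm(ii)] There is $t_0>0$ such that, for $z=x_j+te^{\pi i/4}$ and $0<t\le t_0$,
\[
\big|\cS^g(z)-\ell_n'(z)-\zeta'(z)\big(H(\zeta(z))-\tfrac12\big)\big|\le Ct^{-\kappa}.
\]
\end{enumerate}
\end{proposition}

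The proof occupies this section. We consider two ranges of $z$, each with a number $\fs$
that measures the inhomogeneous terms:
\begin{align*}
&\text{(a)}\quad |\Im z|\ge2\eta,&&\fs=|z|^{-1};\\
&\text{(b)}\quad z=x_j+te^{\pi i/4},\quad 0<t\le\eta/4,&&\fs=(t+1/n)^{\alpha_j}t^{-\kappa}.
\end{align*}
Put $\widetilde P=P/E_n$ on $\D$, and
\[
\|P\|=\sup_{\partial Q}|\widetilde P|
+\sum_{k=1}^m\int_{\Sigma_k}|s-x_k|^{2\alpha_k}|\widetilde P(s)|\,|\mathrm ds|,
\qquad \cN=\|P\|+\fs .
\]
We shall show that $\|P\|\le C\fs$. We use repeatedly the inequality
\begin{equation}\label{eq:dom}
\tau^{2\alpha_k}(\tau+1/n)^{-\alpha_k}\le C\tau^{-\kappa},\qquad 0<\tau\le1 .
\end{equation}
It implies $|g(z)|\le C\fs$ in case (b).

\subsection{Global parametrix}

We first solve the formal limit of \eqref{eq:E}.

\begin{lemma}\label{lem:limit}
Let $F$ be analytic in $\D$, except for at most a simple pole with residue $c$ at a point
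$z\notin\overline Q$. Suppose that $F=O(1/x)$ at infinity, that
$F=O(|x-x_j|^{-\alpha_j})$ at each $x_j$, and that
\begin{equation}\label{eq:limit}
g(x)F(x)=-\frac1{2\pi i}\oint_\Sigma\frac{r(x,s)}{x-s}\,g(s)F(s)\ud s,\qquad
x\in\D\cap Q\setminus\Sigma .
\end{equation}
Then $F(x)=c\,\dfrac{r(x,z)}{x-z}\,\dfrac{d(x)}{d(z)}$. In particular $F=0$ if there is no pole.
\end{lemma}

\begin{proof}
Write $u=\omega(x)$ and $\omega_j=\omega(x_j^+)$. Let $W$ be the interior of the Jordan curve
$\omega(\partial Q)$, slit along the images of the $2m$ half-segments $\Sigma_j\cap\C_\pm$.
These end at the points $\omega_j$ and $\bar\omega_j$, which we remove too. The domain $W$
is simply connected.

We claim that $gd$ extends to a zero-free analytic function $\mathsf D(u)$ on $W$. For $x$
inside $\mathcal C$,
\[
h(x)+m_h(x)=\frac1{2\pi i}\oint_{\mathcal C}\frac{h(s)\omega'(s)}{\omega(s)-u}\ud s ,
\]
which is analytic in $u$. The product of the $j$th factors of $g$ and $d$ is locally a
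constant multiple of $(u-\omega_j)^{b_j}(u-\bar\omega_j)^{\bar b_j}$. On crossing the upper
half of $\Sigma_j$ from right to left, both expressions are multiplied by $e^{-2\pi ib_j}$,
and neither jumps across the other segments. Hence the constant is the same everywhere,
which proves the claim. It also shows that $|\mathsf D(u)|\asymp|u-\omega_j|^{\alpha_j}$
near $\omega_j$.

Put $\Phi(u)=F(x)/(d(x)\sqrt{\omega'(x)})$ on $\omega(\D)$. Equation \eqref{eq:limit} says that
\[
\Phi(u)=-\frac1{2\pi i\,\mathsf D(u)}\oint_\Sigma\frac{\sqrt{\omega'(s)}\,g(s)F(s)}{u-\omega(s)}\ud s
\]
on $W\cap\omega(\D)$. The right side is analytic in $W$. So $\Phi$ extends meromorphically
to the plane punctured at the $\omega_j$ and $\bar\omega_j$. On the half-neighbourhood of
$\omega_j$ that lies in $\omega(\D)$, the function $\Phi$ is bounded, because
$|d(x)|\asymp|x-x_j|^{-\alpha_j}$. On the other half, the last formula bounds $\Phi$ by a
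power of $|u-\omega_j|$. The singularity is therefore at most a pole, and being bounded on
one half it is removable. The same holds at $\bar\omega_j$. Thus $\Phi$ is rational, vanishes
at infinity and has at most a simple pole at $\omega(z)$. Computing its residue gives the
result.
\end{proof}

\subsection{Estimates away from the singularities}

Outside $Q$ the function $\widetilde P$ is $O(1/x)$ at infinity, and it is analytic apart
from a pole with residue $1$ at $z$ in case (a). By the maximum principle,
\begin{equation}\label{eq:out}
\Big|\widetilde P(x)-\frac{\mathbf 1_{\rm(a)}}{x-z}\Big|\le\frac{C\cN}{|x|},\qquad x\notin Q .
\end{equation}
In case (a), $|y-z|^{-1}\le C(1+|y|)/|z|$ for real $y$. Hence
$|\widetilde P(y)|\le C\cN|y|$ for real $|y|\ge R$ in both cases. By (R3),
\[
|T(x)|\le C\cN e^{2C_0n}(1+|x|)^n\int_{|y|>R}|y|^{1+2\sum_k\alpha_k-2n}(1+|y|)^n\ud y .
\]
By (R1) and (R3), $n^{-1}\log|E_n(x^\pm)|$ is bounded near the $x_j$. We can therefore fix
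$R$ so large that
\begin{equation}\label{eq:T}
T(x)=o\big(\cN|E_n(x)|\big)\ \text{ on }\D,\qquad
T(x)=o\big(\cN|E_n(x^\pm)|\big)\ \text{ near }x_j,
\end{equation}
uniformly on compact sets.

\begin{lemma}\label{lem:mid}
We have $|\widetilde P|\le C\cN$ on every compact subset of $\D\cap\overline Q$ on which
$|x-x_k|\ge\eta/3$ for all $k$.
\end{lemma}

\begin{proof}
Equations \eqref{eq:E}, \eqref{eq:out}, \eqref{eq:T} and (R2) give
$|\widetilde P(x)|\le C\cN/\operatorname{dist}(x,\Sigma)$ in a fixed neighbourhood of the
set. There $|\widetilde P|^{1/2}$ is subharmonic and
$\operatorname{dist}(x,\Sigma)^{-1/2}$ is integrable. The mean value inequality over small
discs concludes the proof.
\end{proof}

\subsection{Local parametrix}

Fix $j$, and write $\alpha=\alpha_j$ and $\langle x\rangle=|x-x_j|+1/n$. If we are in case
(b) for this $j$, put
\begin{equation}\label{eq:Ploc}
P^{\rm loc}(x)=E_n(z)e^{V(x)-V(z)}\,\frac{\bu(\zeta(z))\,\bm(\zeta(x))}{x-z}.
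\end{equation}
Otherwise put $P^{\rm loc}=0$.

\begin{lemma}\label{lem:loc}
In the disc $|x-x_j|\le\eta/2$ we have
\begin{equation}\label{eq:loc}
|P(x)-P^{\rm loc}(x)|\le C\cN|E_n(x)|\langle x\rangle^{-\alpha},\qquad
|P^{\rm loc}(x)|\le C\fs\,\frac{|E_n(x)|\langle x\rangle^{-\alpha}}{|x-z|}.
\end{equation}
The integral of $|s-x_j|^{2\alpha}|P^{\rm loc}(s)/E_n(s)|$ over the part of $\Sigma_j$ in
this disc is at most $C\fs$.
\end{lemma}

\begin{proof}
Using Lemma \ref{lem:split}, define
\[
\varphi^\pm(x)=E_n(x^\pm)\Big(-\frac1{2\pi i}\oint_\Sigma k^\pm(x,s)g(s)\widetilde P(s)\ud s
+\mathbf 1_Q(z)g(z)k^\pm(x,z)\Big)-\tfrac12T(x).
\]
By \eqref{eq:E}, $gP=\varphi^++\varphi^-$. The function $\varphi^-$ is analytic in the upper
half-disc and $\varphi^+$ in the lower one. Set $A=\varphi^-$ in $\C_+$ and $A=-\varphi^+$ in
$\C_-$. Then $A_+-A_-=gP$ on the real diameter, and $A=O(|x-x_j|^{-\kappa})$ at $x_j$ for
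each fixed $n$.

On the circle $|x-x_j|=\eta/2$ we have
\begin{equation}\label{eq:circle}
|A|\le C\cN|e^V|e^{-|\Re\zeta|/2},\qquad |P|\le C\cN|e^V|e^{|\Re\zeta|/2}.
\end{equation}
The first bound follows from Lemma \ref{lem:split} and \eqref{eq:T}. The second follows in
the same way from $gP=\varphi^++\varphi^-$ where $|\Re x-x_j|\ge\eta/4$, and from
Lemma \ref{lem:mid} on the rest of the circle.

On the real diameter $g=\phi_n\,\mathsf w(\zeta)$, where $\phi_n$ is analytic in the disc and
$|\phi_n|\asymp n^{-2\alpha}$. By \eqref{eq:jump}, the row vector
\[
\mathbf r(x)=e^{-V(x)}\big(P(x),\ A(x)/\phi_n(x)\big)\,\Psi(\zeta(x))^{-1}
\]
has no jump. It is $O(|x-x_j|^{-\kappa})$ at $x_j$, so this singularity is removable. Its
only possible pole is at $z$, with residue $E_n(z)e^{-V(z)}\bu(\zeta(z))$. By
\eqref{eq:bounds} this residue is at most
\[
C(n\langle z\rangle)^{\alpha}\big(1+(nt)^{-\kappa}\big)\le Cn^\alpha\fs .
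\]
On the circle, $|\mathbf r|\le Cn^\alpha\cN$ by \eqref{eq:bounds} and \eqref{eq:circle}. By
the maximum principle, $\mathbf r$ minus its polar part obeys the same bound inside. Since
$P=e^V\mathbf r\,\bm(\zeta)$, this proves \eqref{eq:loc}.

Finally let $s\in\Sigma_j$ and $\tau=|s-x_j|$, so that $|s-z|\asymp t+\tau$. We claim that
\[
\Big|\frac{P^{\rm loc}(s)}{E_n(s)}\Big|\le C\Big(\frac{\langle z\rangle}{\langle s\rangle}\Big)^{\alpha}
\Big(\frac1{t+\tau}+\frac{(nt)^{-\kappa}}{\tau+1/n}\Big).
\]
For $t+\tau\ge1/n$ this follows from \eqref{eq:bounds}. For $t+\tau<1/n$ use $\bu\bm=1$,
which gives $|\bu(\zeta(z))\bm(\zeta(s))|\le1+C(nt)^{-\kappa}n|s-z|$. By \eqref{eq:dom}, the
required integral is at most
\[
C\langle z\rangle^\alpha\int_0^1\tau^{-\kappa}\Big(\frac1{t+\tau}+\frac{(nt)^{-\kappa}}{\tau+1/n}\Big)\ud\tau
\le C\langle z\rangle^\alpha t^{-\kappa}=C\fs .\qedhere
\]
\end{proof}

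\subsection{Compactness and the proof of Proposition \ref{prop:S}}

Suppose that $\|P\|/\fs\to\infty$ along a sequence of $n\to\infty$ and $z=z_n$. We may assume
that $z_n$ converges on the Riemann sphere. Put $F_n=\widetilde P/\|P\|$. By \eqref{eq:out}
and Lemmas \ref{lem:mid} and \ref{lem:loc}, a subsequence converges locally uniformly in
$\D\setminus\{\lim z_n\}$ to a function $F$. The terms that carry the pole are of relative
size $\fs/\|P\|$ and disappear in the limit. Hence $F$ is analytic in $\D$, and it is
$O(1/x)$ at infinity and $O(|x-x_j|^{-\alpha_j})$ at $x_j$.

By Lemma \ref{lem:loc}, \eqref{eq:dom} and dominated convergence, $gF_n\to gF$ in $L^1$ on
both sides of each $\Sigma_j$. The convergence is uniform on $\partial Q$. As each $F_n$ is
normalized, it follows that $F\ne0$. On the other hand, divide \eqref{eq:E} by
$\|P\|E_n(x)$ and use (R2), \eqref{eq:T} and $\mathbf 1_Q(z)|g(z)|\le C\fs$. In the limit we
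obtain \eqref{eq:limit}, so $F=0$ by Lemma \ref{lem:limit}. This contradiction proves that
\begin{equation}\label{eq:apriori}
\cN\le C\fs\qquad\text{for all large }n .
\end{equation}

By Lemma \ref{lem:char}, $\cS^g(z)-\ell_n'(z)$ is the value of
$\widetilde P(x)-(x-z)^{-1}$ at $x=z$. Since $\eta$ may be taken arbitrarily small, the bound
in (i) follows from \eqref{eq:out} and \eqref{eq:apriori}. For fixed $z$, the compactness
argument above applies to $\widetilde P$ itself. Every limit point satisfies
Lemma \ref{lem:limit} with $c=1$, so
\[
\widetilde P(x)\to\frac{r(x,z)}{x-z}\,\frac{d(x)}{d(z)} .
\]
As $r(x,z)=1+O((x-z)^2)$, the limit in (i) follows. It is locally uniform by Vitali's theorem.

In case (b), \eqref{eq:Ploc} shows that $P^{\rm loc}(x)/E_n(z)-(x-z)^{-1}$ equals
$V'(z)+\zeta'(z)H(\zeta(z))$ at $x=z$. By \eqref{eq:loc} and \eqref{eq:apriori}, this differs
from $\cS^g(z)$ by at most $C\fs\langle z\rangle^{-\alpha_j}=Ct^{-\kappa}$. Since
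$\ell_n'=V'+\zeta'/2$ in $\C_+$, we obtain (ii). \qed

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

We first compute the tilted means. Integrate over two horizontal lines in the strip of $h$,
oriented like $\mathcal C$. Cauchy's formula, applied after subtracting $n/z$ from both
$\cS^g$ and $\ell_n'$, gives $\E_gZ_n[h]=\frac1{2\pi i}\int h\,(\cS^g-\ell_n')\ud z$. By
Proposition \ref{prop:S}(i) and \eqref{eq:d},
\begin{equation}\label{eq:mean1}
\E_gZ_n[h]=\sigma^2(h)+2\Re\sum_{j}b_jm_h(x_j^+)+o(1).
\end{equation}
Next, $\E_gZ_n(x_j)=-\int_{x_j}^{i\infty}(\cS^g-\ell_n')\ud z$. We integrate along the segment
from $x_j$ to $z_0=x_j+\delta e^{\pi i/4}$, and then vertically. Propositions \ref{prop:S} and
\ref{prop:H} give, for small fixed $\delta$,
\[
\E_gZ_n(x_j)=\log d(z_0)+\bar b_j\log\zeta(z_0)+\Lambda(b_j)+O(\delta^{1-\kappa})+o(1).
\]
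Here
\[
\log\zeta(z_0)=\log\big(2\pi n\rho(x_j)\delta\big)-\frac{\pi i}4+O(\delta)+o(1),\qquad
C(z_0,x_j^-)=\log\frac{2\Im\omega(x_j^+)}{\delta}+\frac{\pi i}4+O(\delta).
\]
The branch in the last formula is fixed by the fact that $C(x,\bar x)$ is real. Letting
$n\to\infty$ and then $\delta\to0$, we obtain
\begin{align}
\E_gZ_n(x_j)={}&\bar b_j\log\big(4\pi n\rho(x_j)\Im\omega(x_j^+)\big)+\Lambda(b_j)
+b_jC(x_j^+,x_j^+)+m_h(x_j^+)\notag\\
&+\sum_{k\ne j}\big(b_kC(x_j^+,x_k^+)+\bar b_kC(x_j^+,x_k^-)\big)+o(1).\label{eq:mean2}
\end{align}

We now integrate in the deformation parameter, starting from the undeformed ensemble:
\[
\log\E e^{X_n}=\int_0^1\E_{g^\gamma}X_n\ud\gamma .
\]
The function $g^\gamma$ has data $(\gamma h,\gamma b_j)$, and \eqref{eq:mean1},
\eqref{eq:mean2} hold uniformly for $\gamma\in[0,1]$. Insert them in \eqref{eq:X}. Every
term except $\Lambda$ is linear in $\gamma$, and these terms integrate to the quadratic part
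of \eqref{eq:main}. Finally, by \cite[\S5.17]{DLMF},
$(\log G)'(1+s)=\frac12\log2\pi-\frac12-s+s\,\psi(1+s)$. Hence
\[
2\Re\big(b\,\Lambda(\gamma b)\big)=\frac{\mathrm d}{\mathrm d\gamma}
\log\frac{G(1+\gamma b)G(1+\gamma\bar b)}{G(1+\gamma b+\gamma\bar b)} ,
\]
and $G(1)=1$. This gives the Barnes term in \eqref{eq:main}. \qed

\subsection{Proof of Theorem \ref{thm:models}(b)}

In both parts of the theorem we verify (R2) by Laplace's method, near a fixed base point
for $x$ and one for $z$. Suppose that on the path of integration the real part of the
limiting phase is maximal only at a simple saddle point. Then the method applies uniformly
for nearby $x,z$ and large $n$, after a small deformation near the saddle. It gives the
leading term up to a factor $\varepsilon\in\{0,\pm1\}$, which records how the paths enter
and leave the saddles. We need not track this factor. Indeed, $r$ has no zeros, so
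$\varepsilon$ is locally constant, and $\cR_n(x,x)=1$ forces $\varepsilon=1$. For each of the
two terms at a bulk point, the factor is then fixed on the half-disc where that term
dominates.

Let $a_1,\dots,a_n$ be the eigenvalues of $A_n$. By continuity we may derive formulas
assuming that they are distinct. Put $\Pi(u)=\prod_k(u-a_k)$. Let $u=x+i\xi/\sqrt n$ and
$v=z+\xi'/\sqrt n$, where $\xi,\xi'$ are independent standard Gaussians, and write
$\mathbf E$ for the average over them. The kernel is \cite{BH,Joh}
\begin{equation}\label{eq:Ksource}
K_n(x,y)=\sqrt{\frac n{2\pi}}\sum_k\mathbf E\Big[\frac{\Pi(u)}{(u-a_k)\Pi'(a_k)}\Big]e^{-n(y-a_k)^2/2}.
\end{equation}
Partial fractions and \eqref{eq:orth} give $\cR_n=1+(x-z)\mathbf Ef$ with
$f=(\Pi(u)/\Pi(v)-1)/(u-v)$. Gaussian integration by parts gives
$(x-z)\mathbf Ef=\mathbf E[(u-v)f+n^{-1}(\partial_u+\partial_v)f]$. Therefore
\begin{equation}\label{eq:Rsource}
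\cR_n(x,z)=\mathbf E\bigg[\frac{\Pi(u)}{\Pi(v)}\Big(1-\int\frac{\ud\fa_n(a)}{(u-a)(v-a)}\Big)\bigg].
\end{equation}
This is an integral of $e^{n(S_n(u;x)-S_n(v;z))}$ times the amplitude in parentheses, over a
vertical line in $u$ and a horizontal line in $v$. The phase is
$S_n(u;x)=\frac12(u-x)^2+\int\log(u-a)\ud\fa_n(a)$. Let $S$ be its analogue for $\fa$.

We use the following results of Biane \cite{Bia}. The function $\omega$ maps $\C_+$
conformally onto $\{u\in\C_+:\int|u-a|^{-2}\ud\fa<1\}$ and extends continuously to $\R$.
The Stieltjes transform of $\mu$ is $z-\omega(z)$, and $\rho=\Im\omega/\pi\le1/\pi$. The same
holds for $\fa_n$, with a function $\omega_n$. Since
$1/\omega'=1-\int(\omega-a)^{-2}\ud\fa$, we get $\Re\omega'>0$ in $\C_+$ and on $J$. The
inverse function theorem and Hurwitz's theorem then give (R1), with $R_0=\sup\|A_n\|+3$.
The bounds on $E_n$ in (R3) hold because $\mu_n$ has bounded density and support. To bound
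$K_n$, write the sum in \eqref{eq:Ksource} as the integral of
$\frac{\Pi(u)-\Pi(s)}{(u-s)\Pi(s)}e^{-n(y-s)^2/2}/(2\pi i)$ over the circle $|s|=R_0-2$.
This gives $|K_n(x,y)|\le e^{Cn}(1+|x|)^ne^{-ny^2/4}$, which implies (R3).

By symmetry we take base points $x,z$ in $\C_+$, in $J$, or in $\D\cap\R$. For $u$ we use
the vertical line through $\omega(x)$. Along it, with $q=\Im u>0$,
\[
q^{-1}\partial_q\Re S(u;x)=-1+\frac{\Im x}q+\int\frac{\ud\fa(a)}{|u-a|^2}
\]
is strictly decreasing, and $\Re S(\bar u;x)=\Re S(u;x)-2q\Im x$. So the maximum is attained
only at $\omega(x)$, except when $x\in J$, where it is attained at the two points
$\omega(x^\pm)$. In that case the two halves of the line define $r_n^\pm$. The part of the
line near the $a_k$ is negligible, since $|\Pi(u)|$ and $|\Pi(u)/(u-a_k)|$ increase with
$|q|$.

For $v$ we use the path $\omega(z+t)$, $t\in\R$. Along it,
\[
\Re S(\omega(z+t);z)-\Re S(\omega(z);z)=\int_0^tt'\ud\Re\omega(z+t') .
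\]
This is positive for $t\neq0$ and grows quadratically. For real $z$ the formula holds by
continuity, because the logarithmic potential of $\mu$ is continuous. In that case we
replace $z+t$ by $z+t+i\epsilon$ outside a neighbourhood of $t=0$, with $\epsilon$ small.
The path then avoids the poles and the inequality remains strict.

The saddles of $S_n$ are $\omega_n(x)$ and $\omega_n(z)$. There $S_n''=1/\omega_n'$, and
$S_n(\omega_n(x);x)=\ell_n(x)/n$, since both sides have derivative $x-\omega_n(x)$ and agree
at infinity. The amplitude in \eqref{eq:Rsource} tends to $(x-z)/(\omega(x)-\omega(z))$.
Laplace's method now gives (R2). \qed

\subsection{Proof of Theorem \ref{thm:models}(a)}

Put
\[
\mathsf B(s)=\mathsf M(s)\prod_{k=0}^{n-1}(s-k),\qquad
\mathsf F(s)=\Gamma(s+1)\Gamma(n-s)\mathsf M(s)=(-1)^{n+1}\frac{\pi\,\mathsf B(s)}{\sin\pi s}.
\]
The dual functions satisfy $\int y^sq_k(y)\ud y=\mathsf B(s)/((s-k)\mathsf B'(k))$. Invert this
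Mellin transform on $\Re s=2n$. By Stirling's formula, $\int|\mathsf B(s)||\mathrm ds|\le n!\,e^{Cn}$
on that line, and $|\mathsf B'(k)|=\mathsf F(k)\ge n!\,e^{-Cn}$. This gives the bound on $K_n$
in (R3), with any $R_0>x_*$.

For small $\epsilon>0$ we have
$(z-y)^{-1}=\frac1{2\pi i}\int_{\Re s=-\epsilon}\frac{\pi}{\sin\pi s}(-z)^{-s-1}y^s\ud s$. Hence
\[
\int\frac{K_n(x,y)}{z-y}\ud y=\frac1{2\pi i}\int_{\Re s=-\epsilon}\sum_{k=0}^{n-1}
\frac{\mathsf F(s)}{\mathsf F(k)}\frac{(-x)^k(-z)^{-s-1}}{s-k}\ud s .
\]
Multiply by $x-z$. In the term with $x$, shift $k$ and $s$ by one. In the term with $z$, move
the line to $\Re s=1-\epsilon$; the residue at $s=0$ contributes $-1$. Note that
$1/\mathsf F$ is entire and vanishes at the integers outside $[0,n-1]$. By \eqref{eq:orth},
\begin{equation}\label{eq:Rprod}
\cR_n(x,z)=\frac1{(2\pi i)^2}\int_{\Re s=1-\epsilon}\oint
\frac{\pi x^t(-z)^{-s}}{\sin\pi t}\,
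\frac1{s-t}\Big(\frac{\mathsf F(s)}{\mathsf F(t)}-\frac{\mathsf F(s-1)}{\mathsf F(t-1)}\Big)\ud t\ud s ,
\end{equation}
where the $t$-contour encircles $[0,n]$. There is no pole at $s=t$, so the two contours can
be deformed independently. The $s$-integral converges for $|\arg(-z)|<\pi+\Theta\pi/2$, which
gives the continuation in $z$ required in (R2).

Set $t=nu$ and $s=nv$. With $\beta=\sum_k(\beta_k-\frac12)$, Stirling's formula reads
\begin{gather*}
\mathsf F(nu)\sim c_n\,u^{\beta+1/2}(1-u)^{-1/2}e^{nf(u)},\qquad
-\frac{\mathsf F(nu)}{\mathsf F(nu-1)}\to\mathsf x(u):=\frac{u^{\Theta+1}}{u-1},\\
f(u)=(\Theta+1)u\log u-\Theta u+(1-u)\log(1-u).
\end{gather*}
It is uniform away from $(-\infty,0]\cup\{1\}$, at distance at least $n^{-1/2}$ from
$[1,\infty)$. The resulting formula for $\mathsf B$ remains valid across $(1,\infty)$. Near
the negative axis, the reflection formula gives the corresponding upper bound for
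$1/\mathsf B$, up to a power of $n$.

The phase is $S(u;x)=u\log(-x)-f(u)$, and $f'(u)=(\Theta+1)\log u-\log(1-u)$. By the
Schwarz--Christoffel formula, $f'$ maps $\C_+$ conformally onto the strip
$0<\Im w<(\Theta+1)\pi$ slit along $\pi i+[\log x_*,\infty)$. So for $x\notin[0,x_*]$ there is
a saddle $u(x)$ with $\mathsf x(u(x))=x$ and $u(\infty)=1$. It is simple and ranges over a
bounded set. It continues analytically across $(0,x_*)$, where it is not real. With
$\omega=1/(u-1)$ and $E_n$ as in the theorem, we have $\ell_n'(x)/n\to u(x)/x$. This gives
(R1) and the rest of (R3).

Each contour may be reflected in the real axis, so we may assume that
$\phi=\arg(-x)\in[0,\pi]$, and likewise for $z$. The following lemma is proved in
Appendix \ref{app:paths}.

\begin{lemma}\label{lem:paths}
Let $\phi\in[0,\pi]$ and $x\ne0,x_*$. In the closed upper half-plane there are two paths
through $u(x)$. The first joins $(-\infty,0]$ to $[1,\infty)$, and on it $\Re S(\cdot\,;x)$ is
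maximal only at $u(x)$. The second joins $[0,1]$ to infinity, where it is vertical, and on it
$\Re S(\cdot\,;x)$ is minimal only at $u(x)$.
\end{lemma}

For $u$ we take the first path together with its mirror image. In the upper half-plane the
integrand has exponential size $e^{n\Re S(u;x)}$. At the mirror point it is smaller by the
factor $e^{-2n(\pi-\phi)\Im u}$. For $v$ we take the second path for $z$, continued vertically
down from its endpoint in $[0,1]$. On this continuation $\Re S$ keeps increasing, because
$\Im f'<0$ in $\C_-$. On both vertical ends it grows at least linearly.

As the inequalities are strict, we may perturb the paths away from the saddles so that the
$u$-contour meets $\R$ only to the left of $0$ and to the right of $1$, and the $v$-contour
only in $(0,1)$. A real saddle is crossed horizontally in two cases: by $u$ when $x<0$, and
by $v$ when $z>x_*$. There we use the horizontal segment lying $n^{-1/2}$ above the saddle.
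This changes $nS$ by $O(1)$ at the saddle and makes $e^{2\pi it}$, or $e^{2\pi is}$,
negligible. Where $|s-t|<1$, Cauchy's estimate in $t$ bounds the difference quotient in
\eqref{eq:Rprod} at the cost of a power of $n$.

Thus only the saddles contribute. If $x$ is near $J$ there are two of them, and the two
halves of the $u$-contour define $r_n^\pm$. Otherwise there is one. Near the saddles,
\[
\frac1{s-t}\Big(\frac{\mathsf F(s)}{\mathsf F(t)}-\frac{\mathsf F(s-1)}{\mathsf F(t-1)}\Big)
\sim\frac{\mathsf F(s)}{\mathsf F(t)}\cdot\frac{\mathsf x(v)-\mathsf x(u)}{n\,\mathsf x(v)(v-u)} .
\]
At $u=u(x)$ we have
\[
f''(u)=\frac1{xu'(x)},\qquad S(u;x)=\Theta u-\log(1-u),\qquad (-x)(1-u)=u^{\Theta+1}.
\]
Laplace's method therefore gives the leading term
\[
\frac{E_n(x)}{E_n(z)}\cdot\frac{(x-z)\sqrt{u'(x)u'(z)}}{u(x)-u(z)},\qquad
E_n(x)=\frac{e^{n\Theta(u-1)}}{(u-1)^n}\,u^{\Theta/2-\beta},
\]
up to the factor $\varepsilon$ discussed above. The second quotient is invariant under
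M\"obius transformations of $u$, so it equals $\pm r(x,z)$. Since
$\Theta/2-\beta=\varkappa$, this proves (R2). \qed

\appendix

\section{Confluent hypergeometric parametrix}\label{app:chf}

This is a form of the parametrix of \cite{IK,DIK}, written without lenses. Let $M$ and $U$ be
Kummer's functions, and put $c=1+b+\bar b=1+2\alpha$. Define
\[
\bm=\begin{pmatrix}e^{\zeta/2}M(\bar b,c,-\zeta)\\ e^{-\zeta/2}M(b,c,\zeta)\end{pmatrix},\quad
\mathbf n_+=e^{-\zeta/2}\begin{pmatrix}-\bar b\,U(b+1,c,\zeta)\\ U(b,c,\zeta)\end{pmatrix},\quad
\mathbf n_-=e^{\zeta/2}\begin{pmatrix}U(\bar b,c,-\zeta)\\ -b\,U(\bar b+1,c,-\zeta)\end{pmatrix}.
\]
By Kummer's transformation and the differentiation formulas in \cite[\S13.3]{DLMF}, all three
solve the first equation in \eqref{eq:ode}. The connection formula \cite[13.2.41]{DLMF} reads
\[
\frac{\bm}{\Gamma(c)}=\frac{e^{\mp\pi ib}}{\Gamma(1+\bar b)}\,\mathbf n_+
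+\frac{e^{\pm\pi i\bar b}}{\Gamma(1+b)}\,\mathbf n_-,\qquad \arg\zeta=\mp\frac\pi2 .
\]
On these rays $\mathsf we^{\mp\pi ib}=\zeta^{2\alpha}$ and
$\mathsf we^{\pm\pi i\bar b}=(-\zeta)^{2\alpha}$. Hence \eqref{eq:jump} holds with
\[
\mathbf A=\frac{\Gamma(c)}{\Gamma(1+\bar b)}\,\zeta^{2\alpha}\mathbf n_+\quad(\Re\zeta>0),\qquad
\mathbf A=-\frac{\Gamma(c)}{\Gamma(1+b)}\,(-\zeta)^{2\alpha}\mathbf n_-\quad(\Re\zeta<0).
\]
The bounds \eqref{eq:bounds} follow from \cite[\S\S13.2(iii), 13.7]{DLMF}, uniformly for $b$
in compact sets with $2\alpha>-\kappa$. Since $\operatorname{Tr}B=-2\alpha$, Liouville's
formula shows that $\det\Psi$ is constant in each half-plane. Its value at infinity is
$\Gamma(c)^2/(\Gamma(1+b)\Gamma(1+\bar b))$ in both. The row $\bu$ is also the first row of
the inverse of the fundamental matrix $(\bm,\mathbf n_\pm)$, which gives the second equation
in \eqref{eq:ode}. Finally, as $\zeta\to\infty$ with $|\arg\zeta|\le\pi/3$,
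\begin{equation}\label{eq:asym}
m_1=\frac{\Gamma(c)}{\Gamma(1+b)}e^{\zeta/2}\zeta^{-\bar b}\big(1+O(\zeta^{-1})\big),\qquad
\frac{m_2}{m_1}=O(\zeta^{-1}),\qquad \frac{u_2}{u_1}=O(\zeta^{-1}).
\end{equation}
These expansions are locally uniform when $b$ and $\bar b$ are treated as independent complex
parameters, so they may be differentiated in them.

\section{Proof of Lemma \ref{lem:paths}}\label{app:paths}

For $\phi=\pi$, the level curve used below is the contour employed in \cite{LWZ,FW}.
If $\phi=0$, take the segment $[0,1]$ and the vertical half-line above $u(x)$. Now let
$\phi>0$ and write $u=p+iq$. The region $\Omega=\{u\in\C_+:\Im f'(u)<\phi\}$ is bounded by
$[0,1]$ and by a curve $\Gamma$ from $0$ to $1$. Along $\Gamma$, which contains $u(x)$, the
function $\Re f'$ increases from $-\infty$ to $\infty$. For $\phi=\pi$, the last part of
$\Gamma$ is the real segment from $1+1/\Theta$ to $1$.

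The derivative $\partial_q\Im f'=\Re f''$ has the sign of
\[
(\Theta p+1)q^2+p(p-1)(\Theta p-\Theta-1).
\]
For fixed $p$ this changes sign at most once on $q>0$, and then from negative to positive.
So $\Omega$ meets each vertical line in an interval. Hence $\Gamma$ consists of an upper arc,
on which $p$ increases, possibly preceded by a lower arc in $p\le0$ and followed by a lower
arc in $p\ge1$. On the lower arcs $p$ decreases. Moreover,
\[
\partial_q\Re S=\Im f'-\phi,\qquad
\mathrm d\Re S=\big(\log|x|-\Re f'\big)\ud p\quad\text{along }\Gamma .
\]
Thus $\Re S$ decreases upwards in $\Omega$ and increases upwards outside $\Omega$. On
$\Gamma$, the factor $\log|x|-\Re f'$ is positive before $u(x)$ and negative after it.

Suppose first that $u(x)$ lies on the upper arc. For the first path, follow this arc to both
of its ends, and drop vertically from them to $\R$. For the second path, go vertically up
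from $u(x)$ to infinity. In the other direction go vertically down through $\Omega$; if a
lower arc is met, follow it to its endpoint $0$ or $1$.

Suppose next that $u(x)$ lies on a lower arc. For the first path, drop vertically from
$u(x)$ to $\R$. In the other direction go vertically up to the upper arc, follow it to its
opposite end, and drop to $\R$. For the second path, follow the lower arc to its endpoint
$0$ or $1$. In the other direction follow it until it meets the upper arc, and then go
vertically up.

By the two formulas above, $\Re S$ decreases strictly as we move away from $u(x)$ on the
first path, and increases strictly on the second. \qed

\end{document}
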